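\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{a4wide}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[theorem]

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Gal}{\mathrm{Gal}}

\begin{document}

\title[Octahedral forms of prime power level]
{Octahedral modular forms of prime power level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11F11, 11F80; Secondary 11R16, 11R29, 11R37, 11F33}
\keywords{Modular forms of weight one, octahedral representations, fields ramified at one prime,
trace forms, theta series, class field towers}


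\begin{abstract}
We prove that there are infinitely many primes \(p\) for which
a non-dihedral newform of weight one exists whose level is a power of \(p\).
The forms are octahedral and have level \(p\) or \(p^2\).
For a prime \(p\equiv 5\pmod 8\), such a form exists exactly when
\(3\) divides the class number of \(\Q(\sqrt p)\),
and primes with this property are obtained from the parity of
the Fourier coefficients of two theta series.
For each \(\varepsilon>0\) and arbitrarily large \(X\),
the construction yields more than \(X^{1/3-\varepsilon}\) forms with \(p\le X\),
no two of which are twists of each other.
As an application, the Hilbert class field tower of the \(p\)th cyclotomic field
has at least two stages for infinitely many primes \(p\).
\end{abstract}

\maketitle


\section{Introduction}
\label{s:Intro}

Let \(f\) be a holomorphic cuspidal newform of weight one on \(\Gamma_1(N)\).
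Deligne and Serre \cite{DeSe} attach to \(f\) an odd irreducible representation
\(\rho_f:\Gal(\overline{\Q}\vert\Q)\to\mathrm{GL}_2(\C)\)
of Artin conductor \(N\).
Its image in \(\mathrm{PGL}_2(\C)\) is
a dihedral group or one of the groups \(A_4\), \(S_4\), \(A_5\),
and \(f\) is accordingly called
\textit{dihedral}, \textit{tetrahedral}, \textit{octahedral}, or \textit{icosahedral}.
Forms of the last three types are called \textit{exotic}.
Dihedral forms of prime level are plentiful,
since each non-trivial class character of \(\Q(\sqrt{-p})\), \(p\equiv 3\pmod 4\),
gives rise to one.
An exotic form whose level is a power of \(p\), on the other hand,
requires a non-real field with group \(A_4\), \(S_4\), or \(A_5\)
in which \(p\) is the only ramified prime.

Our purpose is to show that \textit{exotic forms of \(p\)-power level
exist for infinitely many primes \(p\)}.
The forms which we find are octahedral of level \(p\) or \(p^2\).
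We do not settle the finer question
whether the level \(p\) itself occurs infinitely often.

The study of exotic forms ramified at a single prime goes back to Tate and Serre \cite{Se3},
who classified the possibilities at prime level and gave the first examples.
Later work has been devoted to tables and to upper bounds.
Bounds for an individual level are due to Duke \cite{Du} and to Michel and Venkatesh \cite{MiVe},
and bounds on average to Ellenberg \cite{El} and to Bhargava and Ghate \cite{BhGh},
who proved that the number of octahedral forms of prime level is bounded on average.
To our knowledge, it has remained open whether the set of primes in question is infinite.
The obstacle is the need for number fields whose discriminant is a prime or a prime power.
Sieve methods, in the hands of Taniguchi and Thorne \cite{TaTh},
produce cubic and quartic fields whose discriminants have at most three and eight prime factors,
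and the theorem of Merikoski \cite{Me} on primes \(4A^3+27B^2\)
depends on an unproved hypothesis about Hecke eigenvalues.

In section \ref{s:Lift} we embed every cubic field of prime discriminant \(p\equiv 5\pmod 8\)
in a non-real \(S_4\)-field which is unramified at all other primes.
We use Heilbronn's description \cite{He} of \(S_4\)-fields
by quadratic extensions of a cubic field.
The control of signatures through reciprocity at the prime \(2\)
is an idea of Armitage and Fr\"ohlich \cite{ArFr},
and the use of trace forms in embedding problems is due to Serre \cite{Se4}.
The result may be viewed as an arithmetic counterpart of Perko's theorem \cite{Pe}
that a knot group with quotient \(S_3\) also has the quotient \(S_4\).
In section \ref{s:Forms} it is turned into a class number criterion
for the existence of octahedral forms.

The cubic fields are constructed in section \ref{s:Parity}.
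Instead of a sieve we use the old device of Bouniakowsky and Liouville
(cf. \cite[Ch.XIII]{UsHe}),
which recognises a prime times a square by the parity of a representation number.
One odd value, computed by hand, is then propagated by
Serre's principle \cite{Se2} that the coefficients of a modular form modulo \(2\)
are governed by Frobenius classes.
The way in which new fields are forced to appear follows Hartung \cite{Hr}.
Section \ref{s:Count} gives a lower bound for the number of these fields,
and section \ref{s:Main} contains the main theorem and its consequences.


\section{Octahedral fields with a given cubic subfield}
\label{s:Lift}

For an \'etale cubic algebra \(A\) over a field of characteristic zero
and an element \(\beta\in A^\times\),
we denote by \(T_\beta\) the non-degenerate ternary quadratic form
\(x\mapsto\Tr(\beta x^2)\) on \(A\).
Its isometry class depends only on \(\beta\) modulo squares.
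Three standard facts about ternary forms will be needed \cite[Ch.III--IV]{Se1}.
The diagonal form \(\langle a,b,c\rangle\) is isotropic over \(\Q_v\),
if and only if the Hilbert symbol \((-ac,-bc)_v\) equals \(1\).
A unimodular ternary form over \(\Z_\ell\) is isotropic, if \(\ell\) is odd.
A non-degenerate ternary form over \(\Q\) is anisotropic at an even number of places.


\subsection{Dyadic trace forms}
\label{ss:Dyadic}

The first statement is purely local.
Let \(E=\Q_2(\sqrt5)\) be the unramified quadratic extension of \(\Q_2\).

\begin{proposition}
\label{p:Dyadic}
Let \(A=\Q_2\times E\), and let \(U\) be the subgroup of \(A^\times/A^{\times 2}\)
formed by the classes of those units of \(\Z_2\times\mathcal{O}_E\) whose norm is a square.
Then \(T_\beta\) is anisotropic for exactly two classes \(\beta\in U\),
and the trivial class is not one of them.
\end{proposition}

\begin{proof}
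The elements of \(U\) are the classes of \(\beta=(\Nm\eta,\eta)\),
where \(\eta\) runs through the group \(\mathcal{O}_E^\times/\mathcal{O}_E^{\times2}\) of order \(8\).
Put \(\varphi=(1+\sqrt5)/2\).
The norms \(-1\) and \(-5\) of the units \(\varphi\) and \(\sqrt5\)
are independent modulo squares in \(\Q_2\).
The unit \(-1\) has norm \(1\) and is not a square in \(E\),
because \(\Q_2(\sqrt{-1})\) is ramified.
Thus \(-1,\varphi,\sqrt5\) is a basis of
\(\mathcal{O}_E^\times/\mathcal{O}_E^{\times2}\).

The binary form \(\Tr_{E\vert\Q_2}(\eta x^2)\) has determinant \(5\,\Nm\eta\)
and takes the value \(\Tr\,\eta\) at \(x=1\).
It is therefore a hyperbolic plane, if \(\Tr\,\eta=0\),
and isometric to \(\langle\Tr\,\eta,\,5\,\Nm\eta\,\Tr\,\eta\rangle\) otherwise.
Adding the summand \(\langle\Nm\eta\rangle\), we obtain table \ref{tab:Dyadic}.
In the rows without a Hilbert symbol, the form has an obvious rational zero.
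\end{proof}

\renewcommand{\arraystretch}{1.2}
\begin{table}[ht]
\caption{The forms \(T_\beta\) for \(\beta=(\Nm\eta,\eta)\)}
\label{tab:Dyadic}
\begin{center}
\begin{tabular}{|r|rr|l|l|c|}
\hline
\(\eta\) & \(\Nm\eta\) & \(\Tr\,\eta\) & \(T_\beta\) & Hilbert symbol & isotropic \\
\hline
\(1\)               & \(1\)  & \(2\)  & \(\langle 1,2,10\rangle\)   & \((-10,-5)_2=1\) & yes \\
\(-1\)              & \(1\)  & \(-2\) & \(\langle 1,-2,-10\rangle\) & \((10,-5)_2=-1\) & no  \\
\(\varphi\)         & \(-1\) & \(1\)  & \(\langle -1,1,-5\rangle\)  &                  & yes \\
\(-\varphi\)        & \(-1\) & \(-1\) & \(\langle -1,-1,5\rangle\)  &                  & yes \\
\(\pm\sqrt5\)       & \(-5\) & \(0\)  & \(\langle -5,1,-1\rangle\)  &                  & yes \\
\(\varphi\sqrt5\)   & \(5\)  & \(5\)  & \(\langle 5,5,5\rangle\)    & \((-1,-1)_2=-1\) & no  \\
\(-\varphi\sqrt5\)  & \(5\)  & \(-5\) & \(\langle 5,-5,-5\rangle\)  &                  & yes \\
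\hline
\end{tabular}
\end{center}
\end{table}


\subsection{Quadratic extensions of the cubic field}
\label{ss:Quadratic}

\begin{definition}
\label{d:Fields}
Let \(\mathcal{K}\) be the set of isomorphism classes of cubic number fields \(K\)
whose discriminant \(d_K\) is a positive prime congruent to \(5\) modulo \(8\).
\end{definition}

A field \(K\in\mathcal{K}\) with \(d_K=p\) is totally real,
its normal closure \(L\) has the group \(S_3\),
and \(p\mathcal{O}_K=\mathfrak{p}\mathfrak{q}^2\) with two prime ideals of degree one.
Since \(2\) is unramified in \(K\) and \(p\) is not a square in \(\Q_2\),
we have \(K\otimes\Q_2\simeq\Q_2\times E\).

\begin{proposition}
\label{p:Quadratic}
Let \(K\in\mathcal{K}\) have discriminant \(p\).
Then there exists \(\alpha\in K^\times\) with the following properties.
\begin{enumerate}
\item
The three conjugates of \(\alpha\) do not all have the same sign.
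\item
\(K(\sqrt\alpha)\vert K\) is unramified at all finite primes which do not divide \(p\).
\item
The norm \(\Nm\alpha\) is a square in \(\Q\).
\end{enumerate}
\end{proposition}

\begin{proof}
In the idele group \(I\) of \(K\), consider the open subgroup
\[H=K^\times\cdot I^2\cdot\prod_{v\nmid p\infty}\mathcal{O}_v^\times.\]
Let \(v_1,v_2,v_3\) be the real places.
For \(1\le i\le 3\), let \(e_i\) be the idele with component \(-1\)
at the two real places different from \(v_i\) and component \(1\) elsewhere.
We claim that \(e_1\) and \(e_2\) do not both lie in \(H\).

Suppose that they do.
Let \(\beta_1,\beta_2\in K^\times\) be the principal factors
in decompositions of \(e_1,e_2\), and put \(\beta_3=\beta_1\beta_2\).
Each \(\beta_i\) is negative at exactly two real places,
is a square at \(\mathfrak{p}\) and \(\mathfrak{q}\),
and is a unit times a square at every other finite place.
Its norm is positive with even valuations, and is therefore a square.
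In particular, \(\beta_i\) defines a class in the group \(U\) of proposition \ref{p:Dyadic}.

The forms \(T_1\) and \(T_{\beta_i}\) on \(K\) are isotropic at each odd prime \(\ell\ne p\),
since they are isometric to unimodular forms there.
The form \(T_1\) is positive definite, and it is isotropic at \(2\) by proposition \ref{p:Dyadic}.
Hence it must be anisotropic at \(p\).
The form \(T_{\beta_i}\) is indefinite, and it is isometric to \(T_1\) over \(\Q_p\).
Hence it must be anisotropic at \(2\).
Thus the classes of \(\beta_1\), \(\beta_2\), \(\beta_1\beta_2\) in \(U\)
are all non-trivial, and so they are pairwise distinct.
We have found three classes with anisotropic form, contrary to proposition \ref{p:Dyadic}.
This proves the claim.

Since \(I/H\) has exponent \(2\), there is a quadratic character \(\chi\) of \(I/H\)
with \(\chi(e_1)=-1\) or \(\chi(e_2)=-1\).
By class field theory, \(\chi\) belongs to an extension \(K(\sqrt\alpha)\),
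that is, \(\chi(x)=\prod_v(\alpha,x_v)_v\).
The choice of \(\chi\) gives (1), and the definition of \(H\) gives (2).

For a prime \(\ell\ne p\) and \(x\in\Z_\ell^\times\), we have
\((\Nm\alpha,x)_\ell=\prod_{v\mid\ell}(\alpha,x)_v=1\).
Therefore \(\Q(\sqrt{\Nm\alpha})\) is unramified at all primes \(\ell\ne p\),
and it coincides with \(\Q\) or \(\Q(\sqrt p)\).
In the second case we replace \(\alpha\) by \(p\alpha\).
This multiplies the norm by \(p^3\) and preserves (1) and (2),
because \(p\equiv 1\pmod 4\).
\end{proof}


\subsection{The normal closure}
\label{ss:Closure}

\begin{theorem}
\label{t:Lift}
Let \(K\in\mathcal{K}\) have discriminant \(p\).
Then \(K\) is contained in a totally complex Galois extension \(M\vert\Q\) with group \(S_4\)
which is unramified at all primes different from \(p\).
Its quartic subfields are totally complex, and one of the following cases occurs.
\begin{enumerate}
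\item
The inertia group of \(p\) is generated by a \(4\)-cycle,
and the quartic subfields have discriminant \(p^3\).
\item
The inertia group of \(p\) is generated by a transposition,
the quartic subfields have discriminant \(p\),
and the narrow class number of \(K\) is even.
\end{enumerate}
\end{theorem}

\begin{proof}
Take \(\alpha\) as in proposition \ref{p:Quadratic}.
By property (1), \(\alpha\) is irrational,
so its conjugates \(\alpha_1,\alpha_2,\alpha_3\) are distinct and generate \(L\).
The field \(M=\Q(\sqrt{\alpha_1},\sqrt{\alpha_2},\sqrt{\alpha_3})\)
is the normal closure of \(K(\sqrt\alpha)\),
and is thus unramified at all primes different from \(p\).

By property (3), the \(S_3\)-module generated by the \(\alpha_i\) in \(L^\times/L^{\times2}\)
is a quotient of the irreducible module \(\mathbb{F}_2^3/\langle(1,1,1)\rangle\).
It is not zero, because \(L\) is totally real and some \(\alpha_i\) is negative.
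Hence \([M:L]=4\) and \([M:\Q]=24\).
As the product \(\sqrt{\alpha_1}\sqrt{\alpha_2}\sqrt{\alpha_3}\) is rational,
\(\Gal(M\vert\Q)\) permutes the four distinct numbers
\(\pm\sqrt{\alpha_1}\pm\sqrt{\alpha_2}\pm\sqrt{\alpha_3}\)
with an even number of minus signs.
They generate \(M\), so \(\Gal(M\vert\Q)\simeq S_4\).
Complex conjugation is a non-trivial element of the normal four-group \(\Gal(M\vert L)\).
It is therefore a double transposition, and the quartic subfields have no real place.

The prime \(p\ge 5\) is tamely ramified.
Its inertia group is cyclic, with order equal to the least common multiple
of the ramification indices of \(p\) in \(K(\sqrt\alpha)\),
and a generator is an odd permutation, since \(p\) ramifies in \(\Q(\sqrt p)\subset L\).
By property (3), \(v_{\mathfrak{p}}(\alpha)\) and \(v_{\mathfrak{q}}(\alpha)\) have the same parity.
If both are odd, then the prime above \(\mathfrak{q}\) has absolute ramification index \(4\),
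and the generator is a \(4\)-cycle.
If both are even, then \(K(\sqrt\alpha)\vert K\) is unramified at all finite primes,
the narrow class number of \(K\) is even, and the generator is a transposition.
In either case, the exponent of \(p\) in the positive discriminant of a quartic subfield
is \(4\) minus the number of cycles of the generator.
\end{proof}


\section{A class number criterion for octahedral forms}
\label{s:Forms}

The passage from fields to modular forms rests on two known theorems.

According to Tate \cite[\S 6]{Se3},
a continuous homomorphism \(\tilde\rho:\Gal(\overline{\Q}\vert\Q)\to\mathrm{PGL}_2(\C)\)
which is at most tamely ramified at every prime
has a lifting to \(\mathrm{GL}_2(\C)\) of conductor \(\prod_\ell\ell^{m(\ell)}\).
Here \(m(\ell)=0\), if \(\tilde\rho\) is unramified at \(\ell\),
\(m(\ell)=1\), if it is ramified and the decomposition group has cyclic image,
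and \(m(\ell)=2\) in the remaining case.

According to Langlands \cite{La} and Tunnell \cite{Tu},
an odd representation \(\rho:\Gal(\overline{\Q}\vert\Q)\to\mathrm{GL}_2(\C)\)
with projective image \(S_4\) and conductor \(N\)
is isomorphic to \(\rho_f\) for a newform \(f\) of weight one and level \(N\).

\begin{theorem}
\label{t:Criterion}
For a prime \(p\equiv 5\pmod 8\), the following statements are equivalent.
\begin{enumerate}
\item
The class number of \(\Q(\sqrt p)\) is divisible by \(3\).
\item
There exists a cubic field of discriminant \(p\).
\item
There exists an octahedral newform of weight one and level \(p\) or \(p^2\).
\item
There exists an octahedral newform of weight one whose level is a power of \(p\).
\end{enumerate}
Each cubic field of discriminant \(p\) gives rise to a form as in (3),
which has level \(p\) in the first case of theorem \ref{t:Lift}.
Forms arising from non-isomorphic cubic fields are not twists of each other.
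\end{theorem}

\begin{proof}
By Hasse \cite{Ha}, the cubic fields of discriminant \(p\) correspond to
the subgroups of index \(3\) in the class group of \(\Q(\sqrt p)\).
Thus (1) and (2) are equivalent.

Given a cubic field \(K\) of discriminant \(p\), take \(M\) as in theorem \ref{t:Lift}
and embed \(\Gal(M\vert\Q)\) in \(\mathrm{PGL}_2(\C)\).
By Tate's theorem, the resulting projective representation
has a lifting \(\rho\) of conductor \(p\) or \(p^2\).
The image of complex conjugation under \(\rho\) is a non-scalar involution,
so \(\rho\) is odd, and the theorem of Langlands and Tunnell yields (3).
If the inertia group is generated by a \(4\)-cycle \(\tau\),
then a Frobenius element conjugates \(\tau\) into \(\tau^p=\tau\).
Since \(\langle\tau\rangle\) is its own centraliser in \(S_4\),
the decomposition group is cyclic and the conductor is \(p\).
Twisting does not change the field \(M\),
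and \(M\) determines \(K\) up to isomorphism.

Clearly (3) implies (4).
Finally, a form as in (4) defines an \(S_4\)-field unramified at all primes different from \(p\).
It contains a normal field \(L\) with group \(S_3\),
whose quadratic subfield must be \(\Q(\sqrt p)\).
The inertia group of \(p\) in \(S_3\) is cyclic and contains a transposition,
so it has order \(2\).
Hence \(L\vert\Q(\sqrt p)\) is an unramified cyclic cubic extension, which gives (1).
\end{proof}


\section{Construction of the cubic fields}
\label{s:Parity}

We shall find members of \(\mathcal{K}\) among the fields defined by the polynomials
\[X^3-2zX+b\qquad\text{with discriminant}\qquad 32z^3-27b^2,\]
where \(z\) is a prime.
For fixed \(z\), only finitely many \(b\) give a positive discriminant,
and we are going to count the suitable ones modulo \(2\).


\subsection{A parity test}
\label{ss:Test}

For an integer \(n\), let \(g(n)\) be the number of pairs \((s,t)\)
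of positive odd integers with \(n=s^2+4t^2\).
It vanishes unless \(n>0\) and \(n\equiv 5\pmod 8\).
For such \(n\), each representation as a sum of two squares arises from a unique pair \((s,2t)\)
by changes of signs and order.
Jacobi's two square formula therefore gives
\begin{equation}
\label{e:Jacobi}
2g(n)=\sum_{d\mid n}\left(\frac{-4}{d}\right)
\qquad\text{for }n>0,\ n\equiv 5\pmod 8.
\end{equation}

\begin{definition}
\label{d:Count}
For a prime \(z\equiv 5\pmod{12}\), let
\[R(z)=\sum_b g(32z^3-27b^2),\]
where \(b\) runs through the positive integers with
\(b\equiv\pm1\pmod{12}\) and \(z\nmid b\).
\end{definition}

\begin{proposition}
\label{p:Test}
Let \(z\equiv 5\pmod{12}\) be a prime such that \(R(z)\) is odd.
Then there exists a field \(K\in\mathcal{K}\) with the following properties.
\begin{enumerate}
\item
\(d_K<32z^3\) and \(\left(\frac{d_K}{z}\right)=-1\).
\item
\(K\) contains an algebraic integer \(\theta\) with \(\Tr\,\theta=0\) and \(\Tr\,\theta^2=4z\).
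\end{enumerate}
\end{proposition}

\begin{proof}
Choose \(b\) in the range of summation such that \(g(n)\) is odd for \(n=32z^3-27b^2\).
The right side of \eqref{e:Jacobi} is multiplicative.
A prime power \(\ell^e\) exactly dividing \(n\) contributes the factor \(e+1\), if \(\ell\equiv 1\pmod 4\),
and the factor \(\frac12(1+(-1)^e)\), if \(\ell\equiv 3\pmod 4\).
In both cases the factor is even precisely when \(e\) is odd.
Since the product is congruent to \(2\) modulo \(4\),
exactly one prime \(p\) divides \(n\) to an odd power.
Thus \(n=py^2\) with odd \(y\), and \(p\equiv n\equiv 5\pmod 8\).

The polynomial \(P=X^3-2zX+b\) is congruent to \(X^3-X\pm1\) modulo \(3\),
and is therefore irreducible.
Let \(K=\Q(\theta)\) be generated by a zero \(\theta\) of \(P\).
Then (2) holds, and \(n/d_K\) is the square of an integer.

Our conditions on \(b\) imply that \(n\) is coprime to \(6z\).
Let \(\ell\) be a prime divisor of \(n\).
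A triple zero of \(P\) modulo \(\ell\) would have to be \(0\), as \(\ell\ne3\),
and this is impossible, as \(\ell\nmid 2z\).
Hence \(\ell\) is not totally ramified in \(K\).
Since \(\ell\ge5\), it follows that \(\ell^2\nmid d_K\).
Consequently \(d_K\) is squarefree, that is, \(d_K=p\), and \(K\in\mathcal{K}\).

Finally, the congruence \(py^2\equiv-27b^2\pmod z\) shows that
\(\left(\frac{p}{z}\right)=\left(\frac{-3}{z}\right)=-1\).
\end{proof}

\begin{example}
\label{ex:Five}
For \(z=5\), we have \(32z^3=4000\),
and only \(b=1\) and \(b=11\) contribute to \(R(5)\).
The values in table \ref{tab:Five} follow from \eqref{e:Jacobi}.
They give the odd number \(R(5)=3\).
\end{example}

\begin{table}[ht]
\caption{The terms of \(R(5)\)}
\label{tab:Five}
\begin{center}
\begin{tabular}{|r|r|c|c|}
\hline
\(b\)  & \(n=4000-27b^2\) & factorisation    & \(g(n)\) \\
\hline
\(1\)  & \(3973\)         & \(29\cdot137\)   & \(2\)    \\
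\(11\) & \(733\)          & prime            & \(1\)    \\
\hline
\end{tabular}
\end{center}
\end{table}


\subsection{Propagation by Frobenius classes}
\label{ss:Frobenius}

The single value of example \ref{ex:Five} determines the parity of \(R(z)\)
on a set of primes with positive density.

\begin{proposition}
\label{p:Frobenius}
There is a finite Galois extension \(\Omega\vert\Q\),
unramified at all primes different from \(2\) and \(3\), with the following property.
If a prime \(z\ge5\) has the same Frobenius class in \(\Gal(\Omega\vert\Q)\) as the prime \(5\),
then \(z\equiv5\pmod{12}\) and \(R(z)\) is odd.
\end{proposition}

\begin{proof}
Put \(q=e^{2\pi i\tau}\) and \(\vartheta(\tau)=\sum_{n\in\Z}q^{n^2}\).
For \(a\in\lbrace1,5\rbrace\) we define
\[F_a=\vartheta(\tau)
\sum_{\substack{b>0\\ b\equiv\pm a\,(12)}}q^{27b^2}
\sum_{\substack{s>0\\ s\text{ odd}}}q^{s^2}
\sum_{\substack{t>0\\ t\text{ odd}}}q^{4t^2}
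=\sum_{n\ge1}c_a(n)q^n.\]
Each of the four factors is a linear combination of the series
\(\sum_{b\in\Z}\left(\frac{12}{b}\right)q^{27b^2}\)
and of series \(\vartheta(m\tau)\), where \(m\) divides a power of \(6\).
These are modular forms of weight \(\frac12\) \cite[\S 2]{Sh}.
Thus \(F_1\) and \(F_5\) belong to \(M_2(\Gamma_1(N))\)
for a level \(N\) whose prime divisors are \(2\) and \(3\).
Their coefficients are integers, and \(\vartheta\equiv1\pmod 2\) implies
\[c_a(n)\equiv\sum_{\substack{b>0\\ b\equiv\pm a\,(12)}}g(n-27b^2)\pmod 2.\]

Let \(z\equiv5\pmod{12}\) be a prime.
For \(a=1\) and \(n=32z^3\), this sum differs from \(R(z)\)
by the terms with \(b=zb^\prime\), where \(b^\prime\equiv\pm5\pmod{12}\).
Such a term is \(g(z^2m)\) with \(m=32z-27b^{\prime2}\).
If \(m>0\), then \(b^\prime<z\) and thus \(z\nmid m\),
so that \(g(z^2m)=3g(m)\) by \eqref{e:Jacobi}.
Therefore
\begin{equation}
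\label{e:Coefficients}
R(z)\equiv c_1(32z^3)+c_5(32z)\pmod 2.
\end{equation}

The diamond operators and the Hecke operators \(T_z\) with \(z\ge5\)
are simultaneously diagonalisable on \(M_2(\Gamma_1(N))\), over a suitable number field.
Let \(\lambda_i\) be the finitely many systems of Hecke eigenvalues
and \(\varepsilon_i\) the corresponding characters.
Decompose \(F_a\) into eigenvectors,
and let \(u_{a,i}\) be the coefficient of \(q^{32}\) in the \(i\)th component.
Then, for every prime \(z\ge5\),
\begin{equation}
\label{e:Hecke}
c_5(32z)=\sum_i u_{5,i}\,\lambda_i(z),\qquad
c_1(32z^3)=\sum_i u_{1,i}\left(\lambda_i(z)^3-2z\varepsilon_i(z)\lambda_i(z)\right).
\end{equation}
We regard all these algebraic numbers as elements of a finite extension of \(\Q_2\)
with valuation ring \(\mathcal{O}\) and maximal ideal \(\mathfrak{m}\).
For each \(i\) there is a continuous representation
\(\rho_i:\Gal(\overline{\Q}\vert\Q)\to\mathrm{GL}_2(\mathcal{O})\),
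unramified at all primes \(z\ge5\),
under which a Frobenius element of \(z\) has trace \(\lambda_i(z)\)
and determinant \(z\varepsilon_i(z)\) \cite[Th.6.1]{DeSe}.
For an Eisenstein series it is a sum of two characters.

Choose \(e\ge1\) with \(u_{a,i}\mathfrak{m}^e\subseteq\mathfrak{m}\) for all \(a\) and \(i\).
Let \(\Omega\) be the compositum of \(\Q(\zeta_{12})\)
and the fields cut out by the reductions of the \(\rho_i\) modulo \(\mathfrak{m}^e\).
If \(z\) has the same Frobenius class in \(\Omega\) as \(5\),
then \(z\equiv5\pmod{12}\),
and \eqref{e:Hecke} shows that the integers \(c_5(32z)\) and \(c_1(32z^3)\)
have the same parities as for \(z=5\).
By \eqref{e:Coefficients} and example \ref{ex:Five}, we get \(R(z)\equiv R(5)\equiv1\pmod 2\).
\end{proof}

\begin{theorem}
\label{t:Cubic}
Let \(S\) be a finite set of primes congruent to \(5\) modulo \(8\).
Let \(\mathcal{Z}_S\) be the set of primes \(z\ge5\)
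which have the same Frobenius class in \(\Omega\) as \(5\)
and split in \(\Q(\sqrt p)\) for each \(p\in S\).
Then \(\mathcal{Z}_S\) has positive density,
and for each \(z\in\mathcal{Z}_S\) there is a field \(K\in\mathcal{K}\)
with \(d_K\notin S\) which has the properties (1) and (2) of proposition \ref{p:Test}.

In particular, infinitely many primes occur as discriminants of fields in \(\mathcal{K}\).
\end{theorem}

\begin{proof}
Every subfield of \(\Q(\sqrt p\mid p\in S)\) other than \(\Q\) is ramified at some \(p\in S\).
Hence this field is linearly disjoint from \(\Omega\),
and Chebotarev's theorem shows that \(\mathcal{Z}_S\) has positive density.
For \(z\in\mathcal{Z}_S\), the propositions \ref{p:Frobenius} and \ref{p:Test}
provide a field \(K\in\mathcal{K}\) with \(\left(\frac{d_K}{z}\right)=-1\),
and thus \(d_K\notin S\).
Since \(S\) was arbitrary, the last statement follows.
\end{proof}


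\section{A lower bound for the number of cubic fields}
\label{s:Count}

Different primes \(z\) can lead to the same field \(K\).
Property (2) of proposition \ref{p:Test} limits how often this happens.

\begin{theorem}
\label{t:Count}
The series \(\sum_{K\in\mathcal{K}}d_K^{-s}\) diverges for each \(0<s<\frac13\).
\end{theorem}

\begin{proof}
Let \(K\in\mathcal{K}\).
On the lattice \(\Lambda_K\) of integers of \(K\) with trace zero,
\(Q_K(x)=\frac12\Tr\,x^2\) is a positive definite integral binary quadratic form.
The trace maps \(\mathcal{O}_K\) onto \(\Z\), since \(\Tr\,1=3\) and \(3\) is unramified.
So the orthogonal sum \(\Z\oplus\Lambda_K\) has index \(3\) in \(\mathcal{O}_K\),
and \(Q_K\) has the fundamental discriminant \(-3d_K\).
Denote by \(C_K\) the class group of \(\Q(\sqrt{-3d_K})\),
by \(h_K\) its order, and by \(H_K\) the Hilbert class field.

Let \(Z_K\) be the set of odd primes \(z\) such that \(Q_K\) represents \(2z\),
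and let \(Z_K(Y)\) be the number of its elements up to \(Y\).
For \(z\in Z_K\), the ideal class belonging to \(Q_K\) contains an ideal of norm \(2z\).
Thus \(z\) is the norm of a prime ideal in one of at most two fixed classes.
This has three consequences.
\begin{enumerate}
\item
Up to finitely many primes, \(Z_K\) is contained in a set of density at most \(2/h_K\)
which is defined by Frobenius classes in \(H_K\vert\Q\).
\item
\(Z_K(Y)\ll Y/(h_K\log Y)\), uniformly for \(d_K\le(\log Y)^{12}\).
Indeed, by the Siegel--Walfisz theorem for ideal classes \cite{Go},
the number of prime ideals of norm at most \(Y\) in a given class
is asymptotic to \(Y/(h_K\log Y)\), uniformly in this range.
\item
\(Z_K(Y)\ll 1+Y/\sqrt{d_K}\), without restriction.
Indeed, a vector with squarefree value \(2z\) is primitive.
The lattice points of the ellipse \(Q_K\le2Y\) either lie on a line,
and then at most two of them are primitive,
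or their number is bounded by a constant times the area.
\end{enumerate}

Now suppose that the series converges for some \(0<s<\frac13\).
Then only \(O(X^s)\) fields in \(\mathcal{K}\) have \(d_K\le X\).
Siegel's bound \(h_K\gg d_K^{\,s}\) shows that \(\sum_K1/h_K\) converges.
Choose \(P\) with \(\sum_{d_K>P}1/h_K\le\frac18\),
let \(S\) be the set of discriminants \(d_K\le P\),
and let \(\delta>0\) be the density of the set \(\mathcal{Z}_S\) of theorem \ref{t:Cubic}.
Each \(z\in\mathcal{Z}_S\) lies in \(Z_K\) for some \(K\) with \(P<d_K<32z^3\).

The set \(\mathcal{Z}_S\) is defined by Frobenius classes in
\(\Omega_S=\Omega(\sqrt p\mid p\in S)\).
If \(d_K>P\), then the prime \(d_K\) is unramified in \(\Omega_S\).
Its inertia group in the generalised dihedral group \(\Gal(H_K\vert\Q)\)
is generated by an involution outside \(C_K\),
whose normal closure has index \((C_K:C_K^2)=2\), by genus theory.
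Hence \([H_K\cap\Omega_S:\Q]\le2\),
and \(\Gal(H_K\Omega_S\vert\Q)\) has index at most \(2\) in the product of the two Galois groups.
By (1) and Chebotarev's theorem,
\(\mathcal{Z}_S\cap Z_K\) has upper density at most \(4\delta/h_K\).

For any fixed \(P_1>P\), the finitely many sets \(Z_K\) with \(P<d_K\le P_1\)
therefore cover a part of \(\mathcal{Z}_S\) with upper density at most \(\delta/2\).
For the other fields we use (2), if \(d_K\le(\log Y)^{12}\), and (3) otherwise.
As \(Y\to\infty\), we obtain
\[\left(\frac\delta2+o(1)\right)\frac{Y}{\log Y}
\le\sum_{P_1<d_K\le32Y^3}Z_K(Y)
\ll\frac{Y}{\log Y}\sum_{d_K>P_1}\frac1{h_K}
+\frac{Y}{(\log Y)^{12(\frac12-s)}}+Y^{3s},\]
with an implied constant independent of \(P_1\).
The last two terms are \(o(Y/\log Y)\), because \(s<\frac13\).
Thus \(\delta\ll\sum_{d_K>P_1}1/h_K\), which is false for large \(P_1\).
\end{proof}


\section{Octahedral forms for infinitely many primes}
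\label{s:Main}

It remains to combine the criterion of section \ref{s:Forms}
with the fields of the sections \ref{s:Parity} and \ref{s:Count}.

\begin{theorem}
\label{t:Main}
There are infinitely many primes \(p\equiv5\pmod8\)
for which an octahedral newform of weight one and level \(p\) or \(p^2\) exists.

If \(\mathcal{N}(X)\) denotes the number of such forms with \(p\le X\), counted up to twist, then
\[\limsup_{X\to\infty}\frac{\log\mathcal{N}(X)}{\log X}\ge\frac13.\]
\end{theorem}

\begin{proof}
The first statement follows from the theorems \ref{t:Cubic} and \ref{t:Criterion}.
By theorem \ref{t:Criterion},
\(\mathcal{N}(X)\) is at least the number of fields \(K\in\mathcal{K}\) with \(d_K\le X\).
If this number were \(O(X^\sigma)\) for some \(0<\sigma<\frac13\),
then \(\sum_Kd_K^{-s}\) would converge for \(\sigma<s<\frac13\),
contrary to theorem \ref{t:Count}.
\end{proof}

The two cases of theorem \ref{t:Lift} lead to an alternative concerning prime levels.

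\begin{corollary}
\label{c:Alternative}
For infinitely many primes \(p\), there is a totally complex \(S_4\)-extension of \(\Q\)
in which \(p\) is the only ramified prime.
Moreover, at least one of the following statements is true.
\begin{enumerate}
\item
Octahedral newforms of weight one exist at infinitely many prime levels.
\item
There are infinitely many totally complex quartic fields of prime discriminant.
\end{enumerate}
\end{corollary}

\begin{proof}
By theorem \ref{t:Cubic}, theorem \ref{t:Lift} applies to infinitely many primes,
so one of its two cases occurs infinitely often.
The first case gives (1), by theorem \ref{t:Criterion}, and the second case gives (2).
\end{proof}

The same fields yield non-abelian unramified extensions of cyclotomic fields.

\begin{corollary}
\label{c:Tower}
For infinitely many primes \(p\), every imaginary subfield \(k\) of \(\Q(\zeta_p)\)
has an everywhere unramified Galois extension with group \(A_4\).
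In particular, the Hilbert class field of \(k\) has class number divisible by \(4\),
and the Hilbert class field tower of \(k\) has at least two stages.
\end{corollary}

\begin{proof}
Let \(p=d_K\) with \(K\in\mathcal{K}\), and take \(M\) as in theorem \ref{t:Lift}.
Since \(p\equiv5\pmod8\), the degree of \(k\) is divisible by \(4\),
and \(p\) is totally ramified in \(k\).
The ramification index of \(p\) in \(M\) divides \(4\),
so \(Mk\vert k\) is unramified, by Abhyankar's lemma.
The maximal abelian subfield of \(M\) is \(\Q(\sqrt p)\), and it lies in \(k\).
Hence \(\Gal(Mk\vert k)\simeq\Gal(M\vert\Q(\sqrt p))\simeq A_4\).
The compositum of \(M\) with the Hilbert class field of \(k\)
is an unramified extension of the latter,
whose group is the commutator subgroup of \(A_4\), which is abelian of order \(4\).
\end{proof}


\section{Final remarks}
\label{s:Final}

Both cases of theorem \ref{t:Lift} occur already for the cubic field of discriminant \(229\).
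Octahedral forms of level \(229\) are described in \cite[\S 8]{Se3},
and \(X^4+X+1\) defines a totally complex quartic field of discriminant \(229\).

We expect both statements of corollary \ref{c:Alternative} to be true,
but we have proved neither of them separately.
For the first, it would suffice that infinitely many fields in \(\mathcal{K}\)
have odd narrow class number.
The parity test of section \ref{s:Parity} sees only the discriminant of a cubic polynomial
and gives no information about this class number.


\end{document}
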